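\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\SS{\mathbb S}
\def\fa{\mathfrak a}
\def\fp{\mathfrak p}
\def\fg{\mathfrak g}
\def\cP{\mathcal P}
\def\cN{\mathcal N}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\ve{\varepsilon}
\def\vphi{\varphi}
\def\Exp{\operatorname{Exp}}
\def\ad{\operatorname{ad}}
\def\vol{\operatorname{vol}}
\def\jp#1{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lattice points and spherical means]
{Wave estimates, lattice points and\\ spherical means on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/K$ be a symmetric space of noncompact type, of dimension $n$ and
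arbitrary rank. We estimate the integrals of spherical functions over balls,
uniformly in the radius and over the whole unitary spectrum. We deduce that the
error in counting the points of a lattice orbit in a ball of volume $V$ is
$$O\big(V^{\max(\theta,\,n/(n+1))+\ve}\big),$$
where $\theta$ is the spectral exponent of the lattice. This extends the bound
of Selberg and of Lax and Phillips from rank one to every rank. For simple
groups of higher rank, with two possible exceptions, every lattice has
$\theta\le n/(n+1)$. As a second application we prove, for $n\ge3$, the maximal
inequality and the pointwise ergodic theorem for spheres in the optimal range
$p>n/(n-1)$ and at the Lorentz endpoint.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected noncompact semisimple Lie group with finite centre and
without compact factors, and let $K$ be a maximal compact subgroup. We give
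$X=G/K$ the Riemannian distance $d$ defined by the Killing form, and write $n$
for its dimension and $\ell$ for its rank. The ball and the sphere of radius $r$
about $o=eK$ are $B_r$ and $S_r$, and $V(r)$ is the volume of $B_r$. Functions
on $X$ are identified with right $K$-invariant functions on $G$, and Haar
measure is normalized to agree with the Riemannian volume.

For a lattice $\Gamma\subset G$ and $x,y\in X$, put
$$\cN(r;x,y)=\#\{\gamma\in\Gamma: d(x,\gamma y)\le r\}.$$
The lattice point problem asks for the size of the error
$$\mathcal E(r;x,y)=\cN(r;x,y)-\frac{V(r)}{\vol(\Gamma\backslash G)}.$$
One obstruction to a small error is spectral. Let $\pi_0$ be the representation
of $G$ on the functions of mean zero in $L^2(\Gamma\backslash G)$, and let
\begin{equation}\label{theta}
\theta=\limsup_{r\to\infty}\frac{\log\|\pi_0(1_{B_r})\|}{\log V(r)}.
\end{equation}
On real hyperbolic spaces,
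\begin{equation}\label{selberg}
\mathcal E(r;x,y)=O\big(V(r)^{\max(\theta,\,n/(n+1))+\ve}\big).
\end{equation}
For $n=2$ this is Selberg's bound with the exponent $2/3$ (see
\cite[Ch.~12]{iwaniec}). In higher dimensions it is due to Lax and Phillips
\cite{lp}, and \cite{bmw} treats the other spaces of rank one.

In higher rank, the main term goes back to \cite{drs} and \cite{em}. The best
error term known to us is that of Gorodnik and Nevo \cite{gn},
\begin{equation}\label{gnbound}
\mathcal E(r;x,y)=O\big(V(r)^{1-(1-\theta)/(n+1)+\ve}\big).
\end{equation}
The rank one argument uses the fact that the spectrum is tempered outside a
bounded set. In higher rank there are nontempered spherical functions with
arbitrarily large eigenvalue, and this fact is no longer available.

Our principal result, Theorem \ref{count}, is that (\ref{selberg}) nevertheless
holds for every lattice in every rank. By Corollary \ref{simple}, if $G$ is
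simple of rank at least two and is not one of two particular groups, then all
its lattices satisfy
$$\mathcal E(r;x,y)=O\big(V(r)^{n/(n+1)+\ve}\big).$$
For lattices in $SL_3(\R)$, for example, the general bound $\theta\le3/4$ gives
the exponent $23/24$ in (\ref{gnbound}), and we obtain $5/6$.

The proof starts from an idea of M\"uller and Thiele \cite{mt}. They studied
waves on the $ax+b$ groups, which as manifolds are the real hyperbolic spaces.
They showed that, once the square root of the exponential volume growth is
factored out, a spectrally localized wave is described by a phase $e^{\pm irs}$,
where $s$ is the frequency, and a symbol controlled uniformly in the radius $r$.
Integration over spheres then produces only polynomial losses in $r$. We carry
out the same factorization with the Jacobian of the exponential map. In place of
their explicit hypergeometric formulas, we use a radial wave equation whose
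coefficients grow at most polynomially. The outcome is Theorem \ref{ball}. Its
oscillatory term has the tempered size for \emph{every} spherical function of
positive type, and the failure of temperedness enters only in a remainder which
decays rapidly in the frequency.

For complex $G$ the factorization is exact, and it underlies Hebisch's transfer
principle \cite{hebisch}. The same Jacobian is the leading amplitude of the
Hadamard parametrix, which was used for large times by B\'erard \cite{berard}
and on symmetric spaces of higher rank by Anker and Zhang \cite{az}.

Theorem \ref{ball} also settles the sphere averaging problem for these metrics.
Stein's spherical maximal theorem \cite{stein} was extended to actions of groups
of rank one, together with a pointwise ergodic theorem, by Nevo and Stein
\cite{ns}. Ionescu \cite{ionescu} obtained endpoint estimates on the symmetric
spaces of rank one. In higher rank, balls were treated by Margulis, Nevo and
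Stein \cite{mns}, and singular radial averages on complex groups by Cowling and
Nevo \cite{cn}; see the survey \cite{nevo}. We know of no such theorem for
Riemannian spheres in general real groups of higher rank. Theorem \ref{maximal}
provides it for all $G$ with $n\ge 3$, in the optimal range.

We remark that Blomer and Lutsko \cite{bl} have obtained strong error terms for
$SL_m(\mathbb Z)$ in balls of the Hilbert--Schmidt norm. For $m\ge3$ these are
not Riemannian balls, and our results do not cover them. In rank one, Theorem
\ref{count} gives nothing new.

Section \ref{radial} compares radial functions on $X$ with radial functions on
its tangent space, and Section \ref{positive} collects the facts about spherical
functions that we need. The estimate for ball integrals is proved in Section
\ref{asym}. Sections \ref{lattice} and \ref{ergodic} contain the two
applications and are independent of each other.

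We write $\jp t=1+|t|$. Constants $C,c>0$ may change from line to line, also
when they appear as exponents. They never depend on the radius or on the
spherical function.

\section{Radial functions on $X$ and on its tangent space}\label{radial}

In this section we remove the exponential volume growth from the Laplacian.
General references are \cite{helgason} and \cite{gv}.

Let $\fg=\mathfrak k\oplus\fp$ be the Cartan decomposition and $\fa\subset\fp$ a
maximal abelian subspace. Let $\Sigma^+$ be a set of positive roots with
multiplicities $m_\alpha$, let $\fa^+$ be the closed positive chamber, and put
$\rho=\frac12\sum_{\Sigma^+}m_\alpha\alpha$. Then
$n=\ell+\sum_{\Sigma^+}m_\alpha$. We call a function on $X$, on $\fp$ or on the
unit sphere $\SS$ of $\fp$ \emph{radial} if it is $K$-invariant. In higher rank
such a function need not depend on the distance alone.

The map $\Exp Z=(\exp Z)o$ is a diffeomorphism from $\fp$ onto $X$. Its Jacobian
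$J$ is radial, and for $H\in\fa^+$
\begin{equation}\label{jac}
J(H)=\prod_{\alpha\in\Sigma^+}
\Big(\frac{\sinh\alpha(H)}{\alpha(H)}\Big)^{m_\alpha}\le e^{2\rho(H)}.
\end{equation}
In polar coordinates the volume element is $b_r(\omega)^2\,dr\,d\omega$, where
$$b_r(\omega)=r^{(n-1)/2}J(r\omega)^{1/2},\qquad\omega\in\SS.$$
Since $\rho$ points into the interior of the chamber, Laplace's method gives the
familiar estimate
\begin{equation}\label{volume}
|S_r|\asymp V(r)\asymp r^{(\ell-1)/2}e^{2|\rho|r},\qquad r\ge 1/2,
\end{equation}
where $|S_r|$ is the area of $S_r$.

\begin{lemma}\label{logJ}
Every partial derivative of $\log J$ is $O(\jp Z)$ on $\fp$. Consequently, for
$k,M\in\N$ and $r\ge1/2$,
\begin{equation}\label{br}
\|\partial_r^kb_r\|_{C^M(\SS)}\le C\jp r^Ce^{|\rho|r},\qquad
\big|\partial_r^k|S_r|\big|\le C\jp r^C|S_r|.
\end{equation}
\end{lemma}

\begin{proof}
The even function $h(t)=\log(\sinh t/t)$ is holomorphic for
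$|\operatorname{Im}t|<\pi$. It is $O(\jp t)$ for $|\operatorname{Im}t|\le1$,
because its derivative is bounded there. By (\ref{jac}),
$$2\log J(Z)=\operatorname{tr}h(\ad Z).$$
The operator $\ad Z$ is symmetric for a fixed inner product on $\fg$. Hence, if
$Z'\in\fp_\C$ and $\|\ad Z'\|\le1$, the eigenvalues of $\ad(Z+Z')$ lie within
distance $1$ of those of $\ad Z$. Thus $\operatorname{tr}h(\ad(Z+Z'))$ is
holomorphic in such $Z'$ and is $O(\jp Z)$. Cauchy's estimates prove the first
assertion.

It follows that every derivative of $b_r(\omega)$ in $(r,\omega)$ is bounded by
$C\jp r^Cb_r(\omega)$. Together with (\ref{jac}) and
$|S_r|=\int b_r^2\,d\omega$, this gives (\ref{br}).
\end{proof}

Let $\Delta_X$, $\Delta$ and $\Delta_\SS$ be the nonpositive Laplacians of $X$,
$\fp$ and $\SS$. The next lemma is a form of a classical identity
\cite[Ch.~II, \S3]{helgason}. Put
$$q=J^{-1/2}\Delta J^{1/2}=\tfrac12\Delta\log J+\tfrac14|\nabla\log J|^2.$$

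\begin{lemma}\label{transfer}
Let $\vphi$ be a smooth radial function with $\Delta_X\vphi=-\mu^2\vphi$, and
put $v(s,\omega)=b_s(\omega)\vphi(\Exp s\omega)$. Then
\begin{equation}\label{ode}
\partial_s^2v+\mu^2v=D_sv,\qquad
D_s=-\frac{\Delta_\SS}{s^2}+\frac{(n-1)(n-3)}{4s^2}+q(s\omega).
\end{equation}
The operators $D_s$ are real and symmetric on $L^2(\SS)$. They and their
$s$-derivatives preserve radial functions, and for any fixed $r_0>0$
\begin{equation}\label{Ds}
\|(\partial_s^iD_s)b\|_{C^M}\le C\jp s^C\|b\|_{C^{M+2}},\qquad s\ge r_0.
\end{equation}
\end{lemma}

\begin{proof}
Write $\partial_\alpha$ for differentiation along the vector dual to $\alpha$.
The radial parts of $\Delta_X$ and $\Delta$ are
$$\Delta_\fa+\sum_{\Sigma^+}m_\alpha\coth\alpha(H)\,\partial_\alpha
\qquad\text{and}\qquad
\Delta_\fa+\sum_{\Sigma^+}\frac{m_\alpha}{\alpha(H)}\,\partial_\alpha.$$
On radial functions, therefore, $\Delta_X=\Delta+\nabla\log J\cdot\nabla$ in
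exponential coordinates. Hence $u=J^{1/2}\,\vphi\circ\Exp$ satisfies
$$\Delta u+\mu^2u=qu.$$
In polar coordinates this is (\ref{ode}). The function $q$ is radial, and its
derivatives are $O(\jp Z^2)$ by Lemma \ref{logJ}. This gives (\ref{Ds}).
\end{proof}

\section{Spherical functions of positive type}\label{positive}

Let $\cP$ be the set of positive definite spherical functions. Each
$\vphi\in\cP$ has the form $\vphi(g)=\langle\pi(g)e,e\rangle$, with a smooth
$K$-fixed unit vector $e$ in a unitary representation $\pi$. In particular
$|\vphi|\le1$. If $(Z_i)$ is an orthonormal basis of $\fp$, then
$$\Delta_X\vphi=-\mu^2\vphi,\qquad\mu^2=\sum_i\|d\pi(Z_i)e\|^2.$$
We call $\mu=\mu(\vphi)\ge0$ the \emph{frequency} of $\vphi$. Since
$\|\pi(\exp Z)e-e\|\le\mu|Z|$,
\begin{equation}\label{near}
0\le1-\operatorname{Re}\vphi(\Exp Z)\le\tfrac12\mu^2|Z|^2.
\end{equation}

For a compactly supported $K$-biinvariant measure $\nu$, put
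$\hat\nu(\vphi)=\int\vphi\,d\nu$. This is real if $\nu$ is real and invariant
under inversion. We use the spectral theorem for the Gelfand pair $(G,K)$. It
says that in any unitary representation $\pi$, the operators $\pi(\nu)$ vanish
on the orthogonal complement of the $K$-fixed vectors, and that on the $K$-fixed
vectors
\begin{equation}\label{spectral}
\pi(\nu)=\int_\cP\hat\nu(\vphi)\,dE(\vphi)
\end{equation}
for one projection-valued measure $E$. The projection $E(\{1\})$ is the one onto
the $G$-fixed vectors.

Let $\mathbf a(x)\in\fa$ be the Iwasawa coordinate of $x\in X$, so that
$x\in\exp(\mathfrak n)\exp(\mathbf a(x))\,o$, where $\mathfrak n$ is the sum of
the positive root spaces. By Harish-Chandra's formula,
\begin{equation}\label{hc}
\vphi(x)=\vphi_\lambda(x)=\int_Ke^{(i\lambda+\rho)(\mathbf a(kx))}\,dk,
\qquad\lambda=\xi+i\eta\in\fa_\C^*.
\end{equation}
The Helgason--Johnson theorem on bounded spherical functions gives
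$|\eta|\le|\rho|$. Moreover $\mu^2=\langle\lambda,\lambda\rangle+|\rho|^2$ is
real, so
\begin{equation}\label{muxi}
\xi\perp\eta,\qquad\mu^2=|\xi|^2-|\eta|^2+|\rho|^2,\qquad\jp\mu\asymp\jp\xi.
\end{equation}

We shall also quote a theorem of Oh \cite[Theorem 1.1]{oh}. Suppose that $\fg$
is simple and $\ell\ge2$. Let $\cS$ be a set of positive roots which are
nonmultipliable and pairwise strongly orthogonal. Then, uniformly in
$\vphi\in\cP\setminus\{1\}$,
\begin{equation}\label{ohbound}
|\vphi(\Exp H)|\le C_\ve\exp\Big(-(\tfrac12-\ve)\sum_{\beta\in\cS}\beta(H)\Big),
\qquad H\in\fa^+.
\end{equation}

We measure the failure of temperedness by the nondecreasing function
\begin{equation}\label{U}
U_\vphi(r)=\sup_{|Z|\le r}J(Z)^{1/2}|\vphi(\Exp Z)|,\qquad
1\le U_\vphi(r)\le e^{|\rho|r}.
\end{equation}
The following improvement of the upper bound is needed only in Section
\ref{ergodic}.

\begin{lemma}\label{gap}
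For $\vphi\in\cP$ we have
$U_\vphi(r)\le C\jp r^Ce^{|\rho|r}e^{-cr\min(\mu^2,1)}$.
\end{lemma}

\begin{proof}
We show that
\begin{equation}\label{kappa}
J(Z)^{1/2}|\vphi(\Exp Z)|\le C\jp Z^Ce^{\kappa|Z|},\qquad
\kappa^2\le|\rho|^2-c\min(\mu^2,1),
\end{equation}
for some $\kappa=\kappa(\vphi)\ge0$.

Assume first that $\ell=1$. By (\ref{hc}),
$|\vphi(\Exp Z)|\le e^{|\eta||Z|}\vphi_0(\Exp Z)$. Harish-Chandra's estimate
$\vphi_0(\Exp H)\le C\jp H^Ce^{-\rho(H)}$ allows us to take $\kappa=|\eta|$. By
(\ref{muxi}), either $\eta=0$, or $\xi=0$ and $|\eta|^2=|\rho|^2-\mu^2$.

Assume next that $\fg$ is simple and $\ell\ge2$. For $\vphi=1$ take
$\kappa=|\rho|$. Otherwise apply (\ref{ohbound}) with $\cS$ consisting of the
highest root, which is at least $c|H|$ on $\fa^+$. This gives
$\kappa=|\rho|-c$.

In general, $X$, $J$ and $\vphi$ are products over the simple factors, while
$|\rho|^2=\sum|\rho_i|^2$ and $\mu^2=\sum\mu_i^2$. By the Cauchy--Schwarz
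inequality, (\ref{kappa}) holds with $\kappa^2=\sum\kappa_i^2$.
\end{proof}

\section{Estimates for ball integrals}\label{asym}

For $\vphi\in\cP$ with frequency $\mu$ and for $N\in\N$, put
$$\Psi_N(r)=\jp\mu^{-(n-1)/2}+\jp\mu^{-N}U_\vphi(r).$$

\begin{theorem}\label{ball}
Let $k,N\in\N=\{0,1,\dots\}$. There is a constant $C$ such that, for all
$\vphi\in\cP$ and $r\ge1/2$,
$$\Big|\partial_r^k\int_{B_r}\vphi\Big|
\le C\jp r^Ce^{|\rho|r}\jp\mu^{k-1}\Psi_N(r).$$
\end{theorem}

We derive the theorem from two lemmas. With $v$ as in Lemma \ref{transfer} and a
smooth radial function $b$ on $\SS$, let
$$F_b(s)=\int_\SS v(s,\omega)b(\omega)\,d\omega.$$
The first lemma estimates $F_b$ at one small radius, and the second carries the
estimate to all larger radii.

\begin{lemma}\label{start}
There are $r_0\in(0,1/2)$ and $M_0\in\N$ such that
$$|F_b(r_0)|+\jp\mu^{-1}|F_b'(r_0)|\le C\jp\mu^{-(n-1)/2}\|b\|_{C^{M_0}}.$$
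\end{lemma}

\begin{proof}
Since $b$ and $b_s$ are radial, we may insert (\ref{hc}) and drop the
integration over $K$. Thus
\begin{equation}\label{osc}
F_b(s)=\int_\SS e^{i\xi(\mathbf a(\Exp s\omega))}\,
e^{(\rho-\eta)(\mathbf a(\Exp s\omega))}\,b_s(\omega)b(\omega)\,d\omega.
\end{equation}
Here $\eta$ stays in a bounded set. For $|\xi|\le1$ the lemma is clear.

Otherwise let $e\in\fa$ be the unit vector dual to $\xi/|\xi|$, and write the
phase as $s|\xi|\Phi_{s,e}(\omega)$, where
$$\Phi_{s,e}(\omega)=s^{-1}\langle e,\mathbf a(\Exp s\omega)\rangle.$$
The differential of $\mathbf a\circ\Exp$ at $0$ is the orthogonal projection of
$\fp$ onto $\fa$. Hence $\Phi_{s,e}$ is smooth in all variables up to $s=0$, and
$\Phi_{0,e}(\omega)=\langle e,\omega\rangle$. This function has two critical
points on $\SS$, both nondegenerate. By compactness, the same holds for
$\Phi_{r_0,e}$, uniformly in $e$, if $r_0$ is small.

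Stationary phase in $n-1$ variables now bounds (\ref{osc}) at $s=r_0$ by
$C|\xi|^{-(n-1)/2}\|b\|_{C^{M_0}}$. A derivative in $s$ costs at most a factor
$C|\xi|$. We conclude by (\ref{muxi}).
\end{proof}

\begin{lemma}\label{propagate}
For $k,N\in\N$ there are $C$ and $M$ such that, for all $\vphi\in\cP$, all
smooth radial $b$ and all $r\ge r_0$,
\begin{equation}\label{Fb}
|F_b^{(k)}(r)|\le C\jp r^C\jp\mu^k\,\Psi_N(r)\,\|b\|_{C^M}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{ode}) and the symmetry of $D_s$,
\begin{equation}\label{Fode}
F_b''(s)+\mu^2F_b(s)=F_{D_sb}(s).
\end{equation}
Since $\mu$ is real, Duhamel's formula has no exponentially growing factor:
\begin{equation}\label{duhamel}
\begin{split}
F_b(r)={}&F_b(r_0)\cos\mu(r-r_0)+F_b'(r_0)\frac{\sin\mu(r-r_0)}\mu\\
&+\int_{r_0}^r\frac{\sin\mu(r-s)}\mu\,F_{D_sb}(s)\,ds.
\end{split}
\end{equation}
We use $|\sin(\mu t)/\mu|\le2\jp t/\jp\mu$, with the usual reading for $\mu=0$.

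Let $k=0$. We argue by induction on $N$. The case $N=0$ follows from
$|v(r,\omega)|\le r^{(n-1)/2}U_\vphi(r)$. Assume (\ref{Fb}) for $N$, with some
$M$. By Lemma \ref{start}, the first two terms of (\ref{duhamel}) are at most
$$C\jp r\jp\mu^{-(n-1)/2}\|b\|_{C^{M_0}}.$$
In the integral we apply the induction hypothesis to the radial function $D_sb$.
By (\ref{Ds}) and the monotonicity of $\Psi_N$, the integral is at most
$$C\jp r^C\jp\mu^{-1}\Psi_N(r)\|b\|_{C^{M+2}}.$$
As $\jp\mu^{-1}\Psi_N\le\Psi_{N+1}$, this proves (\ref{Fb}) for $N+1$.

The case $k=1$ follows by differentiating (\ref{duhamel}) and using the case
$k=0$. Finally, differentiating (\ref{Fode}) gives
$$F_b^{(k+2)}(s)=-\mu^2F_b^{(k)}(s)+\sum_{i=0}^k\binom ki
\int_\SS\partial_s^{k-i}v\cdot(\partial_s^iD_s)b\,d\omega.$$
The remaining cases follow from this and (\ref{Ds}) by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
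We have
$$\partial_r\int_{B_r}\vphi=\int_{S_r}\vphi
=\int_\SS v(r,\omega)b_r(\omega)\,d\omega.$$
For $k\ge1$ we differentiate this $k-1$ times and apply Lemma \ref{propagate} to
the radial functions $b=\partial_r^ib_r$. Their norms are controlled by
(\ref{br}), which proves the theorem in this case.

Let $k=0$. If $\mu\le1$, then (\ref{jac}) and (\ref{U}) give
$|\int_{B_r}\vphi|\le Cr^ne^{|\rho|r}U_\vphi(r)$, which suffices. If $\mu\ge1$,
Green's formula gives
$$-\mu^2\int_{B_r}\vphi=\int_{S_r}\partial_r\vphi
=\int_\SS(b_r\,\partial_rv-v\,\partial_rb_r)\,d\omega.$$
By Lemma \ref{propagate} and (\ref{br}), the right side is at most
$C\jp r^Ce^{|\rho|r}\jp\mu\Psi_N(r)$ in modulus.
\end{proof}

\section{Counting lattice points}\label{lattice}

We now prove (\ref{selberg}) in every rank. The lattice need not be cocompact,
irreducible or torsion free.

\begin{theorem}\label{count}
Let $\Gamma$ be a lattice in $G$, define $\theta$ by (\ref{theta}), and let
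$\ve>0$. There is a constant $C$, depending on $G$, $\Gamma$ and $\ve$, such
that
$$|\mathcal E(r;x,y)|\le C\,w(x)w(y)\,V(r)^{\max(\theta,\,n/(n+1))+\ve}$$
for all $r\ge1$ and $x,y\in X$, where $w(x)=\cN(2;x,x)^{1/2}$.
\end{theorem}

Let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$, and
let $E$ be its spectral measure (\ref{spectral}). For $t>0$ put
$$\chi_t=\frac{1_{B_t}}{V(t)},\qquad
f_x^t(\Gamma g)=\frac{\#\{\gamma\in\Gamma:d(x,\gamma go)\le t\}}{V(t)}.$$
The function $f_x^t$ is $K$-fixed and has integral $1$. The following local Weyl
bound is standard. We include a proof which applies directly to the continuous
spectrum.

\begin{lemma}\label{weyl}
For $0<\delta\le1$ and $\Lambda\ge1$,
$$\|E(\mu\le\Lambda)f_x^\delta\|_2^2\le C\,w(x)^2\min(\Lambda,1/\delta)^n.$$
\end{lemma}

\begin{proof}
For $0<t\le1$, unfolding gives
$$\|f_x^t\|_2^2=V(t)^{-2}\sum_{\gamma\in\Gamma}
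\vol\big(B(x,t)\cap B(\gamma x,t)\big)\le Cw(x)^2t^{-n}.$$
With $t=\delta$, this proves the bound with $1/\delta$.

Now let $t=1/\Lambda$. By (\ref{near}), $\hat\chi_t(\vphi)\ge1/2$ whenever
$\mu\le\Lambda$. Biinvariant functions commute under convolution, so
$\pi(\chi_t)f_x^\delta=\pi(\chi_\delta)f_x^t$. Hence
$$\|E(\mu\le\Lambda)f_x^\delta\|_2\le2\|\pi(\chi_t)f_x^\delta\|_2
\le2\|f_x^t\|_2\le Cw(x)\Lambda^{n/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
We may assume that $r$ is large. Write $V=V(r)$, let $\delta=V^{-1/(n+1)}$, and
put
$$I(s)=\langle\pi(1_{B_s})f_y^\delta,f_x^\delta\rangle.$$
By unfolding, $I(s)$ is the mean of $\cN(s;x',y')$ over $x'\in B(x,\delta)$ and
$y'\in B(y,\delta)$. Therefore
$$I(r-2\delta)\le\cN(r;x,y)\le I(r+2\delta).$$
Let $s=r\pm2\delta$. The constant functions contribute
$V(s)/\vol(\Gamma\backslash G)$ to $I(s)$, and (\ref{volume}) gives
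$$|V(s)-V|\le C\delta V=CV^{n/(n+1)}.$$

We split the rest of the spectrum at $\Lambda_0=V^\ve$. By (\ref{theta}) and
Lemma \ref{weyl}, the part with $\mu\le\Lambda_0$ contributes at most
$$C\,w(x)w(y)\,V^{\theta+\ve}\Lambda_0^n.$$

Next let $\Lambda=2^j\Lambda_0$ with $j\ge1$. For $\Lambda/2<\mu\le\Lambda$,
Theorem \ref{ball} with $k=0$, together with (\ref{U}) and (\ref{volume}), gives
$$\Big|\int_{B_s}\vphi\Big|
\le C_NV^\ve\big(V^{1/2}\Lambda^{-(n+1)/2}+V\Lambda^{-N}\big).$$
By Lemma \ref{weyl} and the Cauchy--Schwarz inequality, this range of $\mu$
contributes at most the last bound times $Cw(x)w(y)\min(\Lambda,1/\delta)^n$.
Summing over $j$, we have
$$V^{1/2}\sum_\Lambda\Lambda^{-(n+1)/2}\min(\Lambda,1/\delta)^n
\le CV^{1/2}\delta^{-(n-1)/2}=CV^{n/(n+1)}.$$
If $N>n+1/\ve$, we also have
$$V\sum_\Lambda\Lambda^{n-N}\le CV\Lambda_0^{n-N}\le C.$$
This proves the theorem with $(n+1)\ve$ in place of $\ve$.
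\end{proof}

\begin{remark}
If $\Gamma$ is cocompact, then $\mathcal E(r;\cdot,\cdot)$ is the integral
kernel of $\pi_0(1_{B_r})$, so
$$\|\pi_0(1_{B_r})\|\le\vol(\Gamma\backslash G)\sup_{x,y}|\mathcal E(r;x,y)|.$$
For cocompact lattices with $\theta\ge n/(n+1)$, the exponent in Theorem
\ref{count} is therefore optimal. We make no such claim when $\theta<n/(n+1)$.
\end{remark}

For simple groups of higher rank, the exponent $\theta$ can be eliminated.

\begin{corollary}\label{simple}
Assume that $\fg$ is simple, that $\ell\ge2$, and that $\fg$ is neither
$\mathfrak{sl}_3(\mathbb H)$ nor $\mathfrak e_{6(-26)}$. Then every lattice in
$G$ satisfies
$$|\mathcal E(r;x,y)|\le C\,w(x)w(y)\,V(r)^{n/(n+1)+\ve}.$$
\end{corollary}

\begin{proof}
We show that $\theta\le n/(n+1)$. Let $\beta_1$ be the highest root, and let
$\Sigma_{\beta_1}$ be the set of positive roots not orthogonal to it. Repeat
this construction in each irreducible component of the system of roots
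orthogonal to $\beta_1$, and continue in the same way. The result is Kostant's
cascade \cite{kostant}. It consists of a set $\cS$ of strongly orthogonal
nonmultipliable roots and a partition of $\Sigma^+$ into sets $\Sigma_\beta$,
$\beta\in\cS$.

On $\Sigma_\beta\setminus\{\beta\}$, the map
$\alpha\mapsto\beta-\alpha=-s_\beta\alpha$ is an involution which preserves
multiplicities. Hence
$$2\rho=\sum_{\beta\in\cS}c_\beta\beta,\qquad
2c_\beta=m_\beta+\sum_{\alpha\in\Sigma_\beta}m_\alpha
=n-\ell+m_\beta-\sum_{\alpha\in\Sigma^+\setminus\Sigma_\beta}m_\alpha.$$
In particular $c_\beta\ge1$. We claim that $2c_\beta\le n+1$. This is clear if
$m_\beta\le\ell+1$, or if $\Sigma^+\setminus\Sigma_\beta$ contains a Weyl
conjugate of $\beta$.

If $\beta\ne\beta_1$, such a conjugate exists, because $\Sigma_\beta$ is
orthogonal to $\beta_1$ while the Weyl orbit of $\beta$ spans $\fa^*$. If
$\beta=\beta_1$, we need a root of the same length orthogonal to $\beta_1$.
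There is one in every irreducible system of rank at least two except $A_2$ and
$G_2$. For $G_2$ the multiplicities are $1$ or $2$. For $A_2$ they are $1$, $2$,
$4$ or $8$, and the last two values belong to the excluded algebras. This proves
the claim.

Put $\zeta=\frac12\sum_{\cS}\beta$. Since the roots in $\cS$ are orthogonal,
$$|2\rho-\zeta|^2=\sum_{\beta\in\cS}(c_\beta-\tfrac12)^2|\beta|^2
\le\Big(\frac n{n+1}\Big)^2|2\rho|^2.$$
In Cartan coordinates the volume density is at most $Ce^{2\rho(H)}$. Thus
(\ref{ohbound}) gives, for $\vphi\in\cP\setminus\{1\}$ and any $\ve>0$,
$$\int_{B_r}|\vphi|\le C_\ve e^{(|2\rho-\zeta|+\ve)r}.$$
By (\ref{spectral}) and (\ref{volume}), $\theta\le n/(n+1)$.
\end{proof}

For every lattice in $SL_m(\R)$ with $m\ge3$, the resulting exponent is
$1-\frac2{m(m+1)}$. Theorem \ref{count} applies also to the two excluded groups,
but for them (\ref{ohbound}) alone does not give $\theta\le n/(n+1)$.

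\section{Maximal and ergodic theorems for spheres}\label{ergodic}

Let $\sigma_r$ be the $K$-biinvariant probability measure on $G$ which projects
to the normalized area of $S_r$. Let $\Omega$ be either a standard probability
space with an ergodic measure preserving Borel action of $G$, or $G$ itself with
Haar measure and the action by right translations. Write
$\pi(g)f(z)=f(g^{-1}z)$ and $A_r=\pi(\sigma_r)$. In the second case, $A_r$
restricts to the spherical mean operator on $X$.

\begin{theorem}\label{maximal}
Let $n\ge3$ and $p_0=n/(n-1)$. If $f\in L^{p_0,1}(\Omega)$, or if
$f\in L^p(\Omega)$ with $p_0<p<\infty$, then the functions $A_rf$, $r\ge1$, can
be modified on null sets so that $r\mapsto A_rf(z)$ is continuous for almost
every $z$. For this version, put $\cM f=\sup_{r\ge1}|A_rf|$.
\begin{itemize}
\item[(a)] We have $\|\cM f\|_{L^{p_0,\infty}}\le C\|f\|_{L^{p_0,1}}$ and
$\|\cM f\|_p\le C_p\|f\|_p$.
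\item[(b)] If $\Omega$ is a probability space, then $A_rf\to\int_\Omega f$
almost everywhere as $r\to\infty$.
\end{itemize}
\end{theorem}

We use the corresponding result for balls: the operator
\begin{equation}\label{balls}
f\mapsto\sup_{r\ge1}\pi(\chi_r)|f|,\qquad\chi_r=1_{B_r}/V(r),
\end{equation}
is bounded on $L^p(\Omega)$ for every $p>1$. This is proved in \cite{mns} for
probability spaces and in \cite{cs} for $G$.

Fix a continuous probability density $\chi$ on $G$ which depends only on
$d(o,go)$, is supported in $B_1$, and is positive at the identity. Note that
$\hat\sigma_s(\vphi)=|S_s|^{-1}\int_{S_s}\vphi$.

\begin{lemma}\label{symbol}
There is an integer $L\ge1$ such that the functions
$h_\vphi(s)=(1-\hat\chi(\vphi))^L\hat\sigma_s(\vphi)$ satisfy
$$|h_\vphi^{(k)}(s)|\le Cs^{-n}\jp\mu^{k-(n-1)/2}$$
for $\vphi\in\cP$, $s\ge1/2$ and $0\le k\le n$.
\end{lemma}

\begin{proof}
Put $t=\min(\mu^2,1)$. We have $\Psi_n(s)\le2\jp\mu^{-(n-1)/2}U_\vphi(s)$. Thus
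Theorem \ref{ball}, Lemma \ref{gap}, (\ref{volume}) and (\ref{br}) give
$$|\partial_s^k\hat\sigma_s(\vphi)|\le Cs^{C_1}e^{-cst}\jp\mu^{k-(n-1)/2},
\qquad0\le k\le n,$$
for some $C_1>0$. By (\ref{near}), $0\le1-\hat\chi(\vphi)\le2t$. Since
$t^Le^{-cst}\le C_Ls^{-L}$, any $L\ge C_1+n$ will do.
\end{proof}

Put $Q=(I-\pi(\chi))^L$. We decompose $A_rQ$ according to its oscillation in
$r$. Choose $\phi\in C_c^\infty(-\frac14,\frac14)$ with integral $1$ and with
vanishing moments of orders $1,\dots,n-1$. Let $\psi_0=\phi$ and
$$\psi_j(t)=2^j\phi(2^jt)-2^{j-1}\phi(2^{j-1}t),\qquad j\ge1.$$
For integers $j\ge0$ and $k\ge1$, define
$$T_r^jf=\int\psi_j(r-s)A_sQf\,ds,\qquad
\cM_{j,k}f=\sup_{k\le r\le k+1}|T_r^jf|.$$
For almost every $z$, the function $r\mapsto T_r^jf(z)$ is smooth.

\begin{lemma}\label{pieces}
We have
$$\|\cM_{j,k}f\|_1\le C2^j\|f\|_1,\qquad
\|\cM_{j,k}f\|_2\le Ck^{-n}2^{-j(n-2)/2}\|f\|_2.$$
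\end{lemma}

\begin{proof}
The first bound follows from
$$\cM_{j,k}f\le C2^j\int_{k-1/4}^{k+5/4}A_s|Qf|\,ds.$$
In (\ref{spectral}), the operators $T_r^j$ and $\partial_rT_r^j$ have the
multipliers $\psi_j*h_\vphi(r)$ and $\psi_j'*h_\vphi(r)$. For $j\ge1$, the
moments of $\psi_j$ and $\psi_j'$ of orders less than $n$ vanish. Lemma
\ref{symbol} and Taylor's formula therefore give, for $k\le r\le k+1$,
\begin{align*}
|\psi_j*h_\vphi(r)|+2^{-j}|\psi_j'*h_\vphi(r)|
&\le Ck^{-n}\jp\mu^{-(n-1)/2}\min\big(1,(2^{-j}\jp\mu)^n\big)\\
&\le Ck^{-n}2^{-j(n-1)/2}.
\end{align*}
For $j=0$ this is immediate from Lemma \ref{symbol}. As in \cite{stein}, we
apply
$$\sup_{[k,k+1]}|F|^2\le\int_k^{k+1}\big(|F|^2+2|F||F'|\big)\,dr$$
to $F(r)=T_r^jf(z)$ and integrate over $\Omega$. The Cauchy--Schwarz inequality
then yields the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
(a) Let first $f\in L^1\cap L^2$, and write
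$$A_rf=A_r(I-Q)f+A_rQf.$$

We have $I-Q=\pi(\tilde\chi)$, where $\tilde\chi$ is continuous, biinvariant and
supported in $B_L$. The part of $S_r$ inside any ball of radius $L$ has area at
most $V(L+1)$. Indeed, $b_s(\omega)$ increases with $s$, so this area is at most
the volume swept out when that part is pushed outward by distance $1$. By
(\ref{volume}),
$$|\sigma_r*\tilde\chi|\le C|S_r|^{-1}1_{B_{r+L}}\le C\chi_{r+L}.$$
Thus $A_r(I-Q)f$ is dominated by (\ref{balls}). It is continuous in $r$ at
almost every point.

By Lemma \ref{pieces} and since $n\ge3$, the series $\sum_jT_r^jf$ converges
uniformly on each interval $[k,k+1]$, at almost every point. For fixed $r$ it
converges in $L^2$ to $A_rQf$. This provides the continuous version, and
\begin{equation}\label{Mk}
\cM_kf:=\sup_{k\le r\le k+1}|A_rQf|\le\sum_{j\ge0}\cM_{j,k}f,\qquad
\|\cM_kf\|_2\le Ck^{-n}\|f\|_2.
\end{equation}

To reach the endpoint we use Bourgain's summation argument \cite{bourgain}. Let
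$f=1_D$, where $D$ has finite measure $|D|$, and let $\tau,R>0$. Use the $L^1$
bound of Lemma \ref{pieces} for $2^j\le R$ and the $L^2$ bound for $2^j>R$. This
gives
$$|\{\cM_kf>\tau\}|\le C\big(R\tau^{-1}+k^{-2n}R^{2-n}\tau^{-2}\big)|D|.$$
With $R^{n-1}=k^{-2n}/\tau$, the right side is $C(k^{-2}/\tau)^{p_0}|D|$. Since
$L^{p_0,\infty}$ is normable, it follows that $\cM_k$ maps $L^{p_0,1}$ to
$L^{p_0,\infty}$ with norm at most $Ck^{-2}$. We may sum over $k$, and obtain
the first inequality in (a). The second follows by interpolation with the
trivial $L^\infty$ bound.

For general $f$, approximate by functions in $L^1\cap L^2$. By the maximal
inequalities, a subsequence of their averages converges uniformly in $r\ge1$ at
almost every point. The limit is the required version, and it satisfies the same
inequalities.

(b) If $f=Qf'$ with $f'\in L^2$, then $\sum_k\|\cM_kf'\|_2<\infty$ by
(\ref{Mk}). Hence $A_rf\to0=\int f$ almost everywhere.

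The operator $Q$ is self-adjoint, and its kernel consists of the functions with
$\pi(\chi)f=f$. By strict convexity of $L^2$, such a function is fixed by the
support of $\chi$, which generates $G$. By ergodicity it is constant. The
constants and the range of $Q$ therefore span a dense subspace of $L^2$, and
hence of $L^{p_0,1}$. Convergence holds on this subspace, and (a) extends it to
all of $L^{p_0,1}$. This space contains $L^p$ for every $p>p_0$.
\end{proof}

\begin{remark}
Stein's example shows that the range cannot be enlarged. Let
$f(x)=t^{1-n}/\log(1/t)$ for $t=d(o,x)\le1/2$, and let $f=0$ elsewhere. Then
$f\in L^p(X)$ for all $p\le p_0$, but the integral of $f$ over every sphere
through $o$ is infinite. Periodizing $f$ under a cocompact lattice $\Gamma$, we
obtain a function in $L^{p_0}(\Gamma\backslash G)$ whose spherical averages are
unbounded as $r\to\infty$, at every point.
\end{remark}

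\end{document}
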